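\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,float}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Hm}{\mathcal{H}}
\DeclareMathOperator{\sh}{sh}

\begin{document}

\title[Affine quermassintegrals without convexity]{Affine quermassintegral inequalities without convexity\\ via polar projection bodies of marginals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Milman and Yehudayoff proved Lutwak's conjecture that ellipsoids minimize the affine quermassintegrals among convex bodies of given volume in $\R^n$, and they raised the problem of removing convexity. We solve this problem for projections of codimension two: the inequality holds for all Borel sets, with equality only for ellipsoids. For projections of any dimension $k$, we prove it up to the factor $\exp(-\frac{n-k}{n}\log^2(ek))$, and we prove the sharp inequalities for all moments of order $p\geq -n/2$. The case $p=0$ is the sharp averaged Loomis--Whitney inequality for arbitrary sets. The proofs use polar projection bodies of marginals and an extrapolation of transport estimates.
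\end{abstract}

\maketitle

\section{Introduction}

\subsection{Affine and Euclidean projection inequalities: An overview}

Let $1\leq k\leq n-1$. Alexandrov's inequality says that every convex body $K\subset\R^n$ satisfies\footnote{We write $G_{n,k}$ for the Grassmannian of $k$-dimensional subspaces, $dF$ for its Haar probability measure, and $P_F$ for the orthogonal projection onto $F$. Lebesgue measure in the appropriate dimension is $|\cdot|$, the unit ball is $B^n$, and $\omega_n=|B^n|$.}
\begin{equation}\label{A}\tag{A}
\omega_k\Big(\frac{|K|}{\omega_n}\Big)^{\frac kn}\leq\int_{G_{n,k}}|P_FK|\,dF .
\end{equation}
It contains the isoperimetric inequality ($k=n-1$) and Urysohn's inequality ($k=1$). One can try to strengthen \eqref{A} in two ways, by making it affine invariant and by dropping convexity.

For the first, consider the normalized moments
\begin{equation}\label{DefI}
\I_{k,p}(K)=\bigg(\int_{G_{n,k}}\beta_K(F)^p\,dF\bigg)^{\frac1p},\qquad
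\beta_K(F)=\frac{|P_FK|}{\omega_k(|K|/\omega_n)^{k/n}},
\end{equation}
with the geometric mean at $p=0$. They are non-decreasing in $p$, and \eqref{A} reads $\I_{k,1}(K)\geq1$. Grinberg \cite{Grinberg} showed that $\I_{k,-n}$, the normalized \emph{affine quermassintegral}, is affine invariant. Lutwak \cite{Lutwak} conjectured that
\begin{equation}\label{MY}\tag{MY}
\I_{k,-n}(K)\geq1,
\end{equation}
with equality only for ellipsoids. The cases $k=1$ and $k=n-1$ follow from the Blaschke--Santal\'o and Petty projection inequalities. In the higher-rank range $2\leq k\leq n-2$, Paouris and Pivovarov \cite{PP} obtained the lower bound $c^k$, and Milman and Yehudayoff \cite{MY} proved the conjecture. The exponent $-n$ cannot be lowered.

For the second, the model is the Loomis--Whitney inequality \cite{LW}, which holds for every compact set $E$. Averaging it over orthonormal bases gives
\begin{equation}\label{LW}\tag{LW}
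\I_{k,0}(E)\geq\frac{\omega_n^{k/n}}{\omega_k}.
\end{equation}
The $k$th root of this constant is of order $\sqrt{k/n}$. For convex bodies \eqref{MY} improves the constant to $1$, which is the \emph{averaged Loomis--Whitney inequality} of \cite[Section 7.2]{MY}. Zhang \cite{Zhang} extended Petty's inequality to non-convex sets, with projections counted with multiplicity. For projections counted without multiplicity, Karasev, Petrunin, and Plakhov \cite{KPP} recently proved the isoperimetric inequality for the mean shadow of a compact set, which corresponds to $p=1$. When $k=1$, the rearrangement inequality of \cite{BLL} reduces general sets to convex bodies.

The concluding section of \cite{MY} raises the problem of combining the two improvements:
\begin{center}
\emph{Does \eqref{MY} remain true for sets that are not convex?}
\end{center}
To our knowledge, no case with $2\leq k\leq n-2$ was known.

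\subsection{Main results}
Throughout, $E\subset\R^n$ is a Borel set with $0<|E|<\infty$. Its \emph{shadow} on $F\in G_{n,k}$ is
$$
\sh_FE=\{z\in F:\ \Hm^{n-k}(E\cap(z+F^\perp))>0\}.
$$
From now on, $\beta_E$ and $\I_{k,p}(E)$ are defined by \eqref{DefI} with $\sh_FE$ in place of $P_FE$. Nothing changes for convex bodies. Since $\sh_FE\subset P_FE$, all our lower bounds also hold for the ordinary projections of compact sets.

\subsubsection{\textbf{The non-convex case.}}
The proof of \eqref{MY} uses Steiner symmetrization and the convexity of projection volumes along shadow systems of convex bodies. This convexity is not available for general sets. Passing to the convex hull does not help, since it enlarges the projections that we want to bound from below.

\subsubsection{\textbf{An approach via polar projection bodies of marginals.}}
Building on \cite{LYZ,CLYZ,HL}, Dom\'inguez, Li, Tikhonov, Yang, and Yuan \cite{DLTYY} encode the directional smoothness of a function $g$ in its Besov polar projection bodies $\Pi^{*,s}_{p,q}g$. They obtain affine inequalities by bounding $g$ in terms of the volume of such a body and the measure of the support of $g$.

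Proposition \ref{PropSV}, an affine Saint-Venant inequality, has a similar form. We read it as a lower bound for the support, and apply it to the marginals of $\mathbf 1_E$, whose positivity sets are the shadows of $E$. Although $\mathbf 1_E$ need not have any smoothness, almost all of its marginals of codimension $m$ lie in $B^{m/2}_{2,2}$. For $m=2$ the relevant body is therefore $\Pi^*_2$, which is also the endpoint $s=1$ of the family $\Pi^{*,s}_{2,2}$. Its volumes satisfy an exact identity over the Grassmannian (Proposition \ref{PropIdentity}).

\subsubsection{\textbf{The sharp affine inequality in codimension two.}}
In Section \ref{SecCodim} we answer the question above for $k=n-2$.

\begin{thm}\label{ThmA}
Let $n\geq3$. Then $\I_{n-2,-n}(E)\geq1$, that is,
\begin{equation}\label{EqA}
\int_{G_{n,n-2}}|\sh_FE|^{-n}\,dF\leq\frac{\omega_n^{n-2}}{\omega_{n-2}^n}\,|E|^{2-n}.
\end{equation}
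Equality holds if and only if $E$ is an ellipsoid up to a null set.
\end{thm}

\begin{cor}\label{CorA}
If $1\leq k\leq n-2$ and $n-k$ is even, then $\I_{k,p}(E)\geq1$ for all $p\geq-(k+2)$.
\end{cor}

\subsubsection{\textbf{Sharp inequalities in every codimension.}}
For arbitrary $k$ we obtain the sharp constant down to half of the affine exponent.

\begin{thm}\label{ThmB}
Let $1\leq k\leq n-1$ and $p\geq-n/2$. Then $\I_{k,p}(E)\geq1$. Equality holds if and only if $E$ is a ball up to a null set.
\end{thm}

Thus the best constant in \eqref{LW} is $1$ for all $k$. The case $p=-1$ removes convexity from Lutwak's inequality for harmonic quermassintegrals \cite{Lutwak}.

\subsubsection{\textbf{The affine inequality in every codimension.}}
At the affine exponent we lose a factor that is subexponential in $k$, uniformly in $n$.

\begin{thm}\label{ThmC}
Let $1\leq k\leq n-1$. Then
\begin{equation}\label{EqC}
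\I_{k,-n}(E)\geq\exp\Big(-\frac{n-k}{n}\log^2(ek)\Big).
\end{equation}
\end{thm}

\begin{rem}
The ratio of volume radii is $\I_{k,-n}(E)^{1/k}$. By \eqref{EqC}, its infimum over $E$ is always at least $1/5$, and it tends to $1$ as $k\to\infty$, uniformly in $n$. If $n-k=o(n/\log^2n)$, then the infimum of $\I_{k,-n}(E)$ itself tends to $1$. In particular, the estimate of \cite{PP} holds for all Borel sets.
\end{rem}

\subsubsection{\textbf{Summary.}}
Table \ref{Table1} collects the lower bounds. Theorem \ref{ThmC} falls short of the constant $1$, and the sharp form of \eqref{MY} for non-convex sets remains open when $2\leq k\leq n-3$.

\begin{table}[H]
\centering
\begin{tabular}{c|c|c}
Range & Convex bodies & Borel sets\\\hline
$p\geq-n/2$, all $k$ & $1$ & $1$ (Theorem \ref{ThmB})\\
$p\geq-(k+2)$, $n-k$ even & $1$ & $1$ (Corollary \ref{CorA})\\
$p=-n$, $k=n-2$ & $1$ & $1$ (Theorem \ref{ThmA})\\
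$p=-n$, all $k$ & $1$ & $e^{-\frac{n-k}{n}\log^2(ek)}$ (Theorem \ref{ThmC})
\end{tabular}
\vspace{2mm}
\caption{Lower bounds for $\I_{k,p}$. The middle column follows from \eqref{MY}.}
\label{Table1}
\end{table}

\subsubsection{\textbf{Comments on the methods.}}
None of the proofs uses \eqref{MY}. The combination of Plancherel's theorem with an extremal problem for marginals appears, for $k=1$, in the proof of the Blaschke--Santal\'o inequality by Bianchi and Kelly \cite{BK}. The Blaschke--Petkantschin formula plays the same role here as in the inequalities for sections \cite{Grinberg}.

Theorems \ref{ThmB} and \ref{ThmC} start from the Brenier map, in the tradition of Barthe \cite{Barthe} and of Cordero-Erausquin, Nazaret, and Villani \cite{CNV}. Our target densities are powers of $1+|y|^2$, as are the extremals proposed by Baernstein and Loss \cite{BL} for the $k$-plane transform. One transport step gives the exponent $-n/2$, and each further step halves the distance to $-n$. The endpoint is reached by tracking the constants in a one-parameter family of estimates and summing a series, which resembles the extrapolation in \cite{DLTYY}.

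\section{Background}

We put $m=n-k$. For a symmetric matrix $M$ and a subspace $W$, we write $M|_W$ for $P_WMP_W$, regarded as an operator on $W$. We use the convention $1/\infty=0$.

\subsection{Marginals and shadows}
The \emph{marginal} of a Borel function $f\in L^1(\R^n)$ on $F\in G_{n,k}$ is
$$
f_F(z)=\int_{F^\perp}f(z+w)\,dw,\qquad z\in F.
$$
With $\widehat f(y)=\int f(x)e^{-2\pi ix\cdot y}\,dx$, the Fourier transform of $f_F$ is the restriction of $\widehat f$ to $F$. For $f=\mathbf 1_E$ we have $\{f_F>0\}=\sh_FE$ and $\int_Ff_F=|E|$. By Tonelli's theorem, $F\mapsto|\sh_FE|\in(0,\infty]$ is a Borel function that does not change when $E$ is modified on a null set. It is bounded away from zero, because $|E\cap RB^n|\leq\omega_mR^m|\sh_FE|$ for all $R>0$.

\subsection{Integration over the Grassmannian}
Polar coordinates show that, for Borel $\Psi\geq0$,
\begin{equation}\label{Polar}
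\int_{G_{n,k}}\int_F\Psi(y)|y|^{n-k}\,dy\,dF=\frac{k\omega_k}{n\omega_n}\int_{\R^n}\Psi(y)\,dy .
\end{equation}
The Blaschke--Petkantschin formula \cite[Theorem 7.2.1]{SW} states that there is $c_{n,k}>0$ such that, for Borel $\Psi\geq0$ on $(\R^n)^k$,
\begin{equation}\label{BP}
\int_{(\R^n)^k}\Psi=c_{n,k}\int_{G_{n,k}}\int_{F^k}\Psi(y_1,\dots,y_k)\,|\det(y_1,\dots,y_k)|^{n-k}\,dy\,dF .
\end{equation}
The determinant is taken in $F$.

Let $\mathcal P$ be the set of positive definite $n\times n$ matrices of determinant $1$. For $T\in\mathcal P$ we define
\begin{equation}\label{Defw}
w_T(F)=\det(T|_{F^\perp})^{-\frac n2}=\det(T^{-1}|_F)^{-\frac n2},
\end{equation}
where the second equality is Jacobi's identity for complementary minors. Geometrically, $w_T=\beta_{\mathcal E}^{-n}$ for the ellipsoid $\mathcal E=T^{-1/2}B^n$. We have
\begin{equation}\label{Prob}
\int_{G_{n,k}}w_T(F)\,dF=1 .
\end{equation}
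To see this, apply \eqref{BP} to $\Psi=\prod_i e^{-\pi T^{-1}y_i\cdot y_i}$. The left-hand side is $1$. By a linear substitution in $F$, the inner integral on the right is $w_T(F)$ times its value for $T=I$.

\subsection{Monotone transport}
A convex function has a second-order Taylor expansion at almost every interior point of its domain. We write $D^2$ for the Hessian in this sense. It is the density of the absolutely continuous part of the distributional Hessian, whose singular part is positive semidefinite. We use three further facts from \cite{Brenier,McCann95} and \cite[Section 4 and Appendix]{McCann97}.

\begin{enumerate}
\item[(T1)] Let $\nu$ be a positive continuous probability density on $\R^n$. There is a lower semicontinuous convex function $\varphi:\R^n\to(-\infty,\infty]$ such that almost every point of $E$ lies in $U=\operatorname{int}\{\varphi<\infty\}$ and $\nabla\varphi$ pushes $|E|^{-1}\mathbf 1_E\,dx$ forward to $\nu\,dy$. Moreover,
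\begin{equation}\label{MA}
|E|\,\nu(\nabla\varphi)\det D^2\varphi=1\qquad\text{a.e. in }E .
\end{equation}
\item[(T2)] If $v$ is a finite convex function on an open convex set $\Omega\subset\R^m$ and $\rho\geq0$ is Borel, then $\int_\Omega\rho(\nabla v)\det D^2v\leq\int_{\R^m}\rho$.
\item[(T3)] If $D^2\varphi(x)$ exists and is invertible, then the Legendre transform $\varphi^*$ satisfies $D^2\varphi^*(\nabla\varphi(x))=D^2\varphi(x)^{-1}$.
\end{enumerate}

\section{Polar projection bodies of marginals}

\subsection{Definition and basic properties}
For a function $g$ on $\R^k$ and $0<s<1$, the Besov polar projection body $\Pi^{*,s}_{p,q}g$ of \cite{DLTYY} has the gauge
$$
\|\xi\|^{sq}_{\Pi^{*,s}_{p,q}g}=\int_0^\infty t^{-sq}\|g(\cdot+t\xi)-g\|_{L^p}^q\,\frac{dt}{t}.
$$
Its renormalized limit as $s\to1-$ for $p=q=2$ is the body $\Pi^*_2g$ of \cite{LYZ}, given for $g\in W^{1,2}(\R^k)$ by
$$
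\|\xi\|^2_{\Pi^*_2g}=\int_{\R^k}|\nabla g\cdot\xi|^2=J(g)\xi\cdot\xi,\qquad J(g)=\int_{\R^k}\nabla g\otimes\nabla g .
$$
A non-zero $L^2$ function cannot be constant in any direction. Hence $J(g)$ is positive definite for $g\neq0$, and
\begin{equation}\label{Vol}
|\Pi^*_2g|^{-2}=\omega_k^{-2}\det J(g).
\end{equation}
Since $J(g\circ\phi)=\phi^tJ(g)\phi$ for $\phi\in\mathrm{SL}(k)$, this quantity is affine invariant.

\subsection{A sharp lower bound for the support}
We call a function a \emph{cap} if it has the form $c\,(1-|L(z-z_0)|^2)_+$ with $c>0$, $z_0\in\R^k$, and $L$ an invertible linear map. The next inequality is an affine form of Saint-Venant's inequality, and it can be deduced from the affine P\'olya--Szeg\H{o} principle \cite{CLYZ}. We give a direct proof that includes the equality cases.

\begin{prop}\label{PropSV}
Let $g\in W^{1,2}(\R^k)$ be non-negative, and suppose that $A=\{g>0\}$ satisfies $0<|A|<\infty$. Then
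\begin{equation}\label{SV}
(k+2)^k\,\|g\|_{L^1}^{2k}\,|A|^{-(k+2)}\leq|\Pi^*_2g|^{-2}.
\end{equation}
Equality holds if and only if $g$ is a cap.
\end{prop}

\begin{proof}
By affine invariance we may assume that $J(g)$ is a multiple of the identity. Then $\|\nabla g\|_{L^2}^2=k(\det J(g))^{1/k}$, and by \eqref{Vol} the claim becomes
\begin{equation}\label{SV2}
k\,\omega_k^{1/k}\|g\|_{L^1}\leq\Big(\frac{k}{k+2}|A|^{1+\frac2k}\Big)^{\frac12}\|\nabla g\|_{L^2}.
\end{equation}
Let $\mu(t)=|\{g>t\}|$. The isoperimetric inequality and the coarea formula give
$$
k\,\omega_k^{1/k}\int_0^\infty\mu(t)\,dt\leq\int_0^\infty\operatorname{Per}(\{g>t\})\,\mu(t)^{\frac1k}\,dt=\int_A|\nabla g|\,\mu(g)^{\frac1k}.
$$
The decreasing rearrangement $g^*$ satisfies $\mu(g^*(\tau))\leq\tau$. Therefore
$$
\int_A\mu(g)^{\frac2k}\leq\int_0^{|A|}\tau^{\frac2k}\,d\tau=\frac{k}{k+2}|A|^{1+\frac2k},
$$
and \eqref{SV2} follows from the Cauchy--Schwarz inequality.

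If equality holds, then almost every level set of positive measure is a ball, by the equality case of the isoperimetric inequality. So, up to a null set, $A$ is an increasing union of balls of bounded volume, and hence a ball. Let $z_0$ be its center. For such $A$, inequality \eqref{SV2} is exactly
$$
k\|g\|_{L^1}=-\int_A(z-z_0)\cdot\nabla g\,dz\leq\Big(\int_A|z-z_0|^2\,dz\Big)^{\frac12}\|\nabla g\|_{L^2}.
$$
Here equality holds if and only if $\nabla g$ is a negative multiple of $(z-z_0)\mathbf 1_A$, that is, if and only if $g$ is a cap over $A$. A cap with scalar $J(g)$ is supported on a ball, so this also proves the converse.
\end{proof}

\subsection{An identity in codimension two}

\begin{prop}\label{PropIdentity}
Let $k=n-2\geq1$, and let $f\in L^1\cap L^2(\R^n)$ be non-negative and non-zero. Then $f_F\in W^{1,2}(F)$ for almost every $F\in G_{n,k}$, and
\begin{equation}\label{Identity}
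\int_{G_{n,k}}|\Pi^*_2f_F|^{-2}\,dF=\frac{(2\pi)^k}{\omega_k^2}\,\|f\|_{L^2}^{2k}.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{Polar} with $\Psi=|\widehat f|^2$, the integral $\int_F|y|^2|\widehat f(y)|^2\,dy$ is finite for almost every $F$. Since $\widehat f$ is bounded, $f_F\in W^{1,2}(F)$ for these $F$, and
$$
J(f_F)=4\pi^2\int_Fy\otimes y\,|\widehat f(y)|^2\,dy .
$$
The Cauchy--Binet formula gives
$$
\det J(f_F)=\frac{(4\pi^2)^k}{k!}\int_{F^k}\det(y_1,\dots,y_k)^2\prod_{i=1}^k|\widehat f(y_i)|^2\,dy .
$$
Because $n-k=2$, the last integral is the inner integral in \eqref{BP}. By Plancherel's theorem,
$$
\int_{G_{n,k}}\det J(f_F)\,dF=c\,\|f\|_{L^2}^{2k}
$$
with $c$ independent of $f$. For $f(x)=e^{-\pi|x|^2}$ we have $J(f_F)=\pi2^{-k/2}I$ and $\|f\|_{L^2}^2=2^{-n/2}$. Hence $c=(2\pi)^k$, and \eqref{Identity} follows from \eqref{Vol}.
\end{proof}

\begin{rem}
If the volume of $\Pi^*_2f_F$ is replaced by the Euclidean norm $\|\nabla f_F\|_{L^2}$, then \eqref{SV2} and \eqref{Polar} give only the exponent $p=-n/(n-2)$ in Theorem \ref{ThmA}.
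\end{rem}

\section{Transport estimates for shadows}

In this section $1\leq k\leq n-1$ is arbitrary, and $W$ stands for $F^\perp$.

\subsection{An estimate on fibers}

\begin{lem}\label{LemFiber}
Let $\varphi$ and $U$ be as in {\rm(T1)}, let $F\in G_{n,k}$, and let $\rho$ be a positive probability density on $W$. Then
\begin{equation}\label{Fiber}
\int_E\rho(P_W\nabla\varphi)\det(D^2\varphi|_W)\,dx\leq|\sh_FE| .
\end{equation}
If both sides are finite and equal, then $\det(D^2\varphi(x)|_W)=0$ for almost every $x\in U\setminus E$ with $P_Fx\in\sh_FE$.
\end{lem}

\begin{proof}
For almost every $z\in F$, the function $\varphi$ has a second-order expansion at $\Hm^m$-almost every point of $U\cap(z+W)$. At such points its restriction to $z+W$ has gradient $P_W\nabla\varphi$ and Hessian $D^2\varphi|_W$. This restriction is convex, so (T2) gives
$$
\int_{U\cap(z+W)}\rho(P_W\nabla\varphi)\det(D^2\varphi|_W)\,d\Hm^m\leq1 .
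$$
Integrate over $z\in\sh_FE$. The set $\{x\in U:P_Fx\in\sh_FE\}$ contains almost every point of $E$, and the integrand is non-negative. Both assertions follow.
\end{proof}

\subsection{Comparison with ellipsoids}
For an integer $s\geq1$, put
\begin{equation}\label{DefKappa}
\kappa_s=\prod_{l=1}^{s-1}\frac{(1+\frac n{2l})^{k/n}}{1+\frac k{2l}},\qquad\text{so that }\kappa_1=1 .
\end{equation}
In the next result it is essential that the matrix field $S$ does not depend on $F$.

\begin{prop}\label{PropKey}
Let $s\geq1$ be an integer and let $T\in\mathcal P$. There is a measurable map $S:E\to\mathcal P$ such that, for every $F\in G_{n,k}$,
\begin{equation}\label{Key}
\big(\beta_E(F)^{-n}\,w_T(F)\big)^{\frac1{2s}}\leq\kappa_s^{-\frac n{2s}}\fint_Ew_{S(x)}(F)^{\frac1s}\,dx .
\end{equation}
\end{prop}

\begin{proof}
For $d\geq1$, let
\begin{equation}\label{DefZ}
Z_d=\int_{\R^d}(1+|y|^2)^{-\frac d2-s}\,dy=\frac{\pi^{d/2}\,\Gamma(s)}{\Gamma(\frac d2+s)}=\omega_d\prod_{l=1}^{s-1}\Big(1+\frac d{2l}\Big)^{-1}.
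\end{equation}
The same beta integral gives
\begin{equation}\label{Z2}
\int_{\R^m}(1+|z|^2)^{-\frac n2-s}\,dz=\frac{Z_n}{Z_k}.
\end{equation}
Consequently
\begin{align*}
\nu(y)&=Z_n^{-1}\,(1+T^{-1}y\cdot y)^{-\frac n2-s},&&y\in\R^n,\\
\rho(z)&=w_T(F)^{\frac1n}\,\frac{Z_k}{Z_n}\,\big(1+(T|_W)^{-1}z\cdot z\big)^{-\frac n2-s},&&z\in W,
\end{align*}
are probability densities. Let $\varphi$ be given by (T1) for this $\nu$, and set
$$
S=(\det D^2\varphi)^{-\frac1n}D^2\varphi,\qquad a=\rho(P_W\nabla\varphi)\,\nu(\nabla\varphi)^{-\frac mn}
$$
almost everywhere in $E$. Neither $\varphi$ nor $S$ depends on $F$. By \eqref{MA} and \eqref{Defw},
$$
\det(D^2\varphi|_W)=\big(|E|\,\nu(\nabla\varphi)\big)^{-\frac mn}\,w_S(F)^{-\frac2n}.
$$
Thus \eqref{Fiber} reads
\begin{equation}\label{Step1}
|E|^{\frac kn}\fint_Ea\,w_S(F)^{-\frac2n}\,dx\leq|\sh_FE| .
\end{equation}
Let $q=n/(n+2s)$. H\"older's inequality with exponents $1/q$ and $1/(1-q)$ gives
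\begin{equation}\label{Step2}
\Big(\fint_Ea^q\,dx\Big)^{\frac1q}\leq\Big(\fint_Ea\,w_S(F)^{-\frac2n}\,dx\Big)\Big(\fint_Ew_S(F)^{\frac1s}\,dx\Big)^{\frac{2s}n}.
\end{equation}

We now compute the left-hand side. Since $\nabla\varphi$ pushes the normalized measure on $E$ to $\nu$,
$$
\fint_Ea^q\,dx=\int_{\R^n}\rho(P_Wy)^q\,\nu(y)^{1-\frac{qm}n}\,dy .
$$
Substitute $y=T^{1/2}\eta$ and put $V=T^{1/2}W$. Then $(T|_W)^{-1}P_Wy\cdot P_Wy=|P_V\eta|^2$. As $q(\frac n2+s)=\frac n2$, the integral equals
$$
w_T(F)^{\frac qn}\Big(\frac{Z_k}{Z_n}\Big)^qZ_n^{\frac{qm}n-1}\int_{\R^n}(1+|P_V\eta|^2)^{-\frac n2}(1+|\eta|^2)^{-\frac k2-s}\,d\eta .
$$
Integration over $V^\perp$ turns the last factor into $Z_k(1+|P_V\eta|^2)^{-s}$. By \eqref{Z2}, the integral in $\eta$ is therefore $Z_n$. Using \eqref{DefKappa} and \eqref{DefZ}, we find
$$
\Big(\fint_Ea^q\,dx\Big)^{\frac1q}=w_T(F)^{\frac1n}Z_kZ_n^{-\frac kn}=\kappa_s\,\omega_k\,\omega_n^{-\frac kn}\,w_T(F)^{\frac1n}.
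$$
Together with \eqref{Step1} and \eqref{Step2}, this gives
$$
\kappa_s\,w_T(F)^{\frac1n}\leq\beta_E(F)\Big(\fint_Ew_S(F)^{\frac1s}\,dx\Big)^{\frac{2s}n},
$$
which is \eqref{Key}.
\end{proof}

\section{The affine inequality in codimension two}\label{SecCodim}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Let $k=n-2$ and $f=\mathbf 1_E$. For almost every $F$ we have $f_F\in W^{1,2}(F)$, and Proposition \ref{PropSV} gives
\begin{equation}\label{PA1}
n^k|E|^{2k}\,|\sh_FE|^{-n}\leq|\Pi^*_2f_F|^{-2}.
\end{equation}
If $|\sh_FE|=\infty$, this holds trivially and is strict. Integrate over $F$ and use \eqref{Identity}. Since $2\pi\omega_{n-2}=n\omega_n$, we obtain \eqref{EqA}. Moreover, equality holds in \eqref{EqA} if and only if
\begin{equation}\label{PA2}
f_F\text{ is a cap for almost every }F\in G_{n,k}.
\end{equation}

Property \eqref{PA2} is invariant under invertible affine maps of $\R^n$. Indeed, for $\phi\in\mathrm{GL}(n)$, the marginal of $\mathbf 1_{\phi E}$ on $F$ is a multiple of a linear image of the marginal of $\mathbf 1_E$ on $\phi^tF$, and the map $F\mapsto\phi^tF$ preserves null sets. The marginals of $\mathbf 1_{B^n}$ are the caps $\pi(1-|z|^2)_+$. So ellipsoids satisfy \eqref{PA2}.

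Conversely, assume \eqref{PA2}. Then $E$ has essentially bounded shadows on finitely many subspaces that span $\R^n$, so $E$ is essentially bounded. After an affine map, the uniform probability measures on $E$ and on $B^n$ have the same mean and the same covariance matrix. The same is then true of their marginals. A cap of integral $1$ is determined by its mean $z_0$ and its covariance matrix, which is a fixed multiple of $(L^tL)^{-1}$. Hence the two measures have the same marginal on almost every $F$. Their Fourier transforms agree on almost every $F$, and thus everywhere by continuity. It follows that $E=B^n$ up to a null set.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorA}]
For a subspace $H$ of dimension $j$, let $r(H)=(|\sh_HE|/\omega_j)^{1/j}$, where $\sh_{\R^n}E=E$. If $F\subset H$, then $\sh_F(\sh_HE)=\sh_FE$ by Tonelli's theorem.

Let $\dim H=j+2$ with $j\geq k$. Apply Theorem \ref{ThmA} in $H$ to $\sh_HE$, or to an exhaustion of this set if its measure is infinite. We find that the average of $r(F)^{-j(j+2)}$ over all $j$-dimensional $F\subset H$ is at most $r(H)^{-j(j+2)}$. By Jensen's inequality, the same holds with $k(k+2)$ in place of $j(j+2)$. Averaging over $H$ for $j=k,k+2,\dots,n-2$ gives
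$$
\int_{G_{n,k}}r(F)^{-k(k+2)}\,dF\leq r(\R^n)^{-k(k+2)}.
$$
This says that $\I_{k,-(k+2)}(E)\geq1$, and the claim follows by monotonicity in $p$.
\end{proof}

\section{Proof of Theorem \ref{ThmB}}

\subsection{The inequality}
Take $s=1$ and $T=I$ in Proposition \ref{PropKey}:
\begin{equation}\label{PB1}
\beta_E(F)^{-\frac n2}\leq\fint_Ew_{S(x)}(F)\,dx .
\end{equation}
By \eqref{Prob}, the right-hand side has integral $1$ over $G_{n,k}$. Hence $\I_{k,p}(E)\geq\I_{k,-n/2}(E)\geq1$ for all $p\geq-n/2$. Balls give equality.

\subsection{The Hessian in the equality case}
Assume that $\I_{k,p}(E)=1$ for some $p\geq-n/2$, and rescale so that $|E|=\omega_n$. Then both sides of \eqref{PB1} are finite, positive, and equal for almost every $F$. For these $F$, equality holds in \eqref{Step1} and \eqref{Step2}. Let $\varphi$ be the potential used there, and put
$$
N(y)=(1+|y|^2)^{\frac12}(I+y\otimes y).
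$$
We claim that
\begin{equation}\label{PB2}
D^2\varphi(x)=N(\nabla\varphi(x))\qquad\text{for almost every }x\in E .
\end{equation}

Write $y=\nabla\varphi(x)$. By \eqref{MA}, both matrices in \eqref{PB2} have determinant $(1+|y|^2)^{(n+2)/2}$. Equality in \eqref{Step2} means that $w_{S(x)}(F)$ is proportional to $a(x)^{n/(n+2)}$ as a function of $x$. Substituting the definitions of $S$ and $a$, we see that
$$
R_x(W):=\frac{\det(D^2\varphi(x)|_W)}{\det(N(y)|_W)}=\frac{\det(D^2\varphi(x)|_W)}{(1+|y|^2)^{m/2}(1+|P_Wy|^2)}
$$
is essentially independent of $x$, for almost every $W$. Each $R_x$ is continuous on $G_{n,m}$. By Fubini's theorem, there are a function $R$ and a set $E_0$ of full measure in $E$ such that $R_x=R$ for all $x\in E_0$.

Fix a subspace $W'$ of dimension $m-1$. Its orthogonal complement $H$ has dimension $k+1\geq2$. For $x\in E_0$ and unit vectors $\theta\in H$,
$$
R(W'\oplus\R\theta)=\frac{Q_x(\theta)}{D_x(\theta)},\qquad D_x(\theta)=(1+|P_{W'}y|^2)|\theta|^2+(y\cdot\theta)^2,
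$$
where $Q_x$ is a quadratic form on $H$. Since the image measure of $\nabla\varphi$ has a density, we can choose $x,x'\in E_0$ for which $P_H\nabla\varphi(x)$ and $P_H\nabla\varphi(x')$ are linearly independent. Then $D_x$ and $D_{x'}$ have different top eigenspaces, so they are not proportional. They are positive definite forms in at least two variables, and hence irreducible real polynomials. The identity $Q_xD_{x'}=Q_{x'}D_x$ now shows that $D_x$ divides $Q_x$. Thus $R$ is constant on the set of $W$ that contain $W'$.

Any two elements of $G_{n,m}$ are joined by a finite chain in which consecutive members share a subspace of dimension $m-1$. So $R$ is constant. Diagonalize the forms $D^2\varphi(x)$ and $N(y)$ simultaneously. Then any $m$ of the $n$ eigenvalues of $N(y)^{-1}D^2\varphi(x)$ have the same product. As $1\leq m<n$, these positive eigenvalues are all equal. Their product is $1$, which proves \eqref{PB2}.

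\subsection{Identification of the set}
Let $\psi_0(y)=(1+|y|^2)^{1/2}$, so that $D^2\psi_0=N^{-1}$. The range of $\nabla\varphi$ is dense, and therefore $\varphi^*$ is finite on $\R^n$. By \eqref{PB2} and (T3), we have $D^2\varphi^*=D^2\psi_0$ almost everywhere. The distributional Hessian of $\varphi^*-\psi_0$ is thus positive semidefinite, so $\varphi^*-\psi_0$ is convex.

In particular, $\partial\varphi^*$ is strongly monotone on bounded sets. Since $\partial\varphi$ is locally bounded in $U$, it follows that $\varphi$ is differentiable in $U$ and $\nabla\varphi$ is locally Lipschitz. The map
$$
\Theta=\nabla\psi_0\circ\nabla\varphi:\ U\to B^n
$$
is then locally Lipschitz, and $D\Theta=I$ almost everywhere in $E$.

Next we consider $U\setminus E$. By the last part of Lemma \ref{LemFiber} and Fubini's theorem, almost every $x\in U\setminus E$ has the following property: $\det(D^2\varphi(x)|_W)=0$ for almost every $W$ with $\Hm^m(E\cap(x+W))>0$. These $W$ form a set of positive measure, by \eqref{Polar} on $G_{n,m}$. A positive semidefinite form of rank at least $m$ is definite on almost every $W$. Hence
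$$
\operatorname{rank}D\Theta(x)=\operatorname{rank}D^2\varphi(x)\leq m-1\leq n-2\qquad\text{for almost every }x\in U\setminus E .
$$
The cofactor matrix therefore satisfies $\operatorname{cof}D\Theta=\mathbf 1_E\,I$ almost everywhere in $U$. Piola's identity $\operatorname{div}\operatorname{cof}D\Theta=0$ holds in the sense of distributions for locally Lipschitz maps. It shows that $\mathbf 1_E$ is constant on the connected open set $U$. So $E=U$ up to a null set, and $\Theta$ is a translation that maps $U$ into $B^n$. Since $|U|=\omega_n$, the set $E$ is a ball up to a null set. \qed

\section{Proof of Theorem \ref{ThmC}}

Let $u=\beta_E^{-n}$, a bounded non-negative function on $G_{n,k}$. For integers $s\geq1$, set
$$
C_s=\sup_{T\in\mathcal P}\int_{G_{n,k}}u^{1-\frac1s}\,w_T^{\frac1s}\,dF,
$$
with $u^0=1$. By \eqref{Prob}, $C_1=1$. Given $T\in\mathcal P$, multiply \eqref{Key} by $u^{1-1/s}$ and integrate. Since $S$ does not depend on $F$,
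$$
\int_{G_{n,k}}u^{1-\frac1{2s}}\,w_T^{\frac1{2s}}\,dF\leq\kappa_s^{-\frac n{2s}}\fint_E\int_{G_{n,k}}u^{1-\frac1s}\,w_{S(x)}^{\frac1s}\,dF\,dx\leq\kappa_s^{-\frac n{2s}}C_s .
$$
Therefore
\begin{equation}\label{PC1}
C_{2s}\leq\kappa_s^{-\frac n{2s}}\,C_s .
\end{equation}
Replacing $1+\frac n{2l}$ by the smaller number $1+\frac k{2l}$ in \eqref{DefKappa}, we get
\begin{equation}\label{PC2}
n\log\frac1{\kappa_s}\leq m\sum_{l=1}^{s-1}\log\Big(1+\frac k{2l}\Big).
\end{equation}
We iterate \eqref{PC1} along $s=1,2,4,\dots$ and use \eqref{PC2}. For every $N\geq1$,
$$
\log C_{2^N}\leq m\sum_{l=1}^\infty\log\Big(1+\frac k{2l}\Big)\sum_{j:\,2^j>l}2^{-j-1}\leq m\sum_{l=1}^\infty\frac1{l+1}\log\Big(1+\frac k{2l}\Big).
$$
In the last series, the terms with $l\leq k$ contribute at most $\log^2(k+1)$. The remaining terms contribute at most $\sum_{l>k}\frac k{2l(l+1)}<\frac12$. Moreover,
$$
\log^2(ek)-\log^2(k+1)\geq\log^2(ek)-\log^2(2k)\geq1-\log^22>\tfrac12 .
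$$
Hence $\log C_{2^N}\leq m\log^2(ek)$ for all $N$. Taking $T=I$ and applying Fatou's lemma, we conclude that
$$
\int_{G_{n,k}}\beta_E^{-n}\,dF\leq\liminf_{N\to\infty}\int_{G_{n,k}}u^{1-2^{-N}}\,dF\leq\exp\big((n-k)\log^2(ek)\big).
$$
This is \eqref{EqC}. \qed

\begin{thebibliography}{99}

\bibitem{BL} A. Baernstein II and M. Loss, \emph{Some conjectures about $L^p$ norms of $k$-plane transforms}, Rend. Sem. Mat. Fis. Milano \textbf{67} (1997), 9--26.

\bibitem{Barthe} F. Barthe, \emph{On a reverse form of the Brascamp--Lieb inequality}, Invent. Math. \textbf{134} (1998), 335--361.

\bibitem{BK} G. Bianchi and M. Kelly, \emph{A Fourier analytic proof of the Blaschke--Santal\'o inequality}, Proc. Amer. Math. Soc. \textbf{143} (2015), 4901--4912.

\bibitem{BLL} H. J. Brascamp, E. H. Lieb, and J. M. Luttinger, \emph{A general rearrangement inequality for multiple integrals}, J. Funct. Anal. \textbf{17} (1974), 227--237.

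\bibitem{Brenier} Y. Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. \textbf{44} (1991), 375--417.

\bibitem{CLYZ} A. Cianchi, E. Lutwak, D. Yang, and G. Zhang, \emph{Affine Moser--Trudinger and Morrey--Sobolev inequalities}, Calc. Var. Partial Differential Equations \textbf{36} (2009), 419--436.

\bibitem{CNV} D. Cordero-Erausquin, B. Nazaret, and C. Villani, \emph{A mass-transportation approach to sharp Sobolev and Gagliardo--Nirenberg inequalities}, Adv. Math. \textbf{182} (2004), 307--332.

\bibitem{DLTYY} O. Dom\'inguez, Y. Li, S. Tikhonov, D. Yang, and W. Yuan, \emph{New approach to affine Moser--Trudinger inequalities via Besov polar projection bodies}, arXiv preprint, May 2024.

\bibitem{Grinberg} E. L. Grinberg, \emph{Isoperimetric inequalities and identities for $k$-dimensional cross-sections of convex bodies}, Math. Ann. \textbf{291} (1991), 75--86.

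\bibitem{HL} J. Haddad and M. Ludwig, \emph{Affine fractional $L^p$ Sobolev inequalities}, Math. Ann. \textbf{388} (2024), 1091--1115.

\bibitem{KPP} R. Karasev, A. Petrunin, and A. Plakhov, \emph{An isoperimetric inequality for mean shadow}, arXiv:2606.10608.

\bibitem{LW} L. H. Loomis and H. Whitney, \emph{An inequality related to the isoperimetric inequality}, Bull. Amer. Math. Soc. \textbf{55} (1949), 961--962.

\bibitem{Lutwak} E. Lutwak, \emph{Inequalities for Hadwiger's harmonic Quermassintegrals}, Math. Ann. \textbf{280} (1988), 165--175.

\bibitem{LYZ} E. Lutwak, D. Yang, and G. Zhang, \emph{Sharp affine $L_p$ Sobolev inequalities}, J. Differential Geom. \textbf{62} (2002), 17--38.

\bibitem{McCann95} R. J. McCann, \emph{Existence and uniqueness of monotone measure-preserving maps}, Duke Math. J. \textbf{80} (1995), 309--323.

\bibitem{McCann97} R. J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. \textbf{128} (1997), 153--179.

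\bibitem{MY} E. Milman and A. Yehudayoff, \emph{Sharp isoperimetric inequalities for affine quermassintegrals}, J. Amer. Math. Soc. \textbf{36} (2023), 1061--1101.

\bibitem{PP} G. Paouris and P. Pivovarov, \emph{Small-ball probabilities for the volume of random convex sets}, Discrete Comput. Geom. \textbf{49} (2013), 601--646.

\bibitem{SW} R. Schneider and W. Weil, \emph{Stochastic and Integral Geometry}, Springer, Berlin, 2008.

\bibitem{Zhang} G. Zhang, \emph{The affine Sobolev inequality}, J. Differential Geom. \textbf{53} (1999), 183--202.

\end{thebibliography}

\end{document}
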